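\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Intermediate phase of the asymmetric contact process]{The Asymmetric Contact Process Has an\\ Intermediate Phase for Every Asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

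\begin{abstract}
We consider the nearest-neighbor contact process on $\Z$ with different infection rates to the right and to the left. We prove Schonmann's conjecture that, however small the asymmetry, the critical value for local survival is strictly larger than the critical value for survival. This was previously known for strong asymmetry. The result follows from a bound which holds in the whole survival region and on its boundary: the difference between the two edge speeds is at least a universal constant times the difference between the two rates. We also prove that the drift of the critical process is strictly increasing in the asymmetry, and that the edge speeds determine the rates.
\end{abstract}

\subjclass[2020]{60K35, 82B43}
\keywords{Contact process, edge speed, local survival, oriented percolation}

\maketitle

\section{Introduction}

This paper is about the contact process on $\Z$ with a preferred direction. An infected site recovers at rate $1$, infects its right neighbor at rate $\lambda_r$, and infects its left neighbor at rate $\lambda_\ell$. The systematic study of this model was started by Schonmann~\cite{Sch86}. It interpolates between the standard contact process, where $\lambda_r=\lambda_\ell$, and the one-sided process, where $\lambda_\ell=0$; see~\cite{Gri81,Lig85} for background on these.

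Start with a single infected site at the origin. The process \emph{survives} if, with positive probability, there are infected sites at all times. It \emph{survives locally} if, with positive probability, the origin is infected at arbitrarily large times. Write $\lambda=(\lambda_r,\lambda_\ell)=(p\beta,(1-p)\beta)$ with $p\in[0,1]$, and let
\begin{align*}
\beta_1(p)&:=\inf\{\beta:\text{the process survives}\},\\
\beta_2(p)&:=\inf\{\beta:\text{the process survives locally}\}.
\end{align*}
Then $0<\beta_1(p)<\infty$ and $\beta_1(p)\le\beta_2(p)$. In the symmetric case, Durrett's complete convergence theorem~\cite{Dur80} gives $\beta_1(\frac12)=\beta_2(\frac12)$. An asymmetric process may instead survive by traveling away from the origin, as was shown in~\cite{Sch86}.

\begin{theorem}[Schonmann]
\label{thm:sch}
If $p$ is close enough to $0$ or $1$, then $\beta_1(p)<\beta_2(p)$.
\end{theorem}

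Indeed, when $\lambda_\ell<1$ the leftmost infected site drifts to the right, and a large $\lambda_r$ still produces survival. Numerical bounds of this kind cannot separate the two critical values for all $p$ near $\frac12$. Schonmann conjectured that they are distinct for every $p\ne\frac12$. The later work of Schinazi~\cite{Sci94} and Sweet~\cite{Swe97} on the intermediate phase assumes that they are distinct, and to our knowledge this has been established only under sufficient asymmetry. Our first result is the conjecture.

\begin{theorem}
\label{thm:main}
For every $p\neq\frac12$, we have $\beta_1(p)<\beta_2(p)$.
\end{theorem}

The other results concern edge speeds. Let $\alpha_r(\lambda)$ be the asymptotic speed to the right of the rightmost infected site, starting from $(-\infty,0]$. Let $\alpha_\ell(\lambda)$ be the asymptotic speed to the left of the leftmost infected site, starting from $[0,\infty)$. Either of them may be negative. Put
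\[
W:=\alpha_r+\alpha_\ell .
\]
We have $W\ge0$ whenever the process survives, and $W=0$ when $\beta=\beta_1(p)$ (see \S\ref{sec:speed}). In the next two theorems, $c>0$ is a universal constant.

\begin{theorem}
\label{thm:drift}
If $W(\lambda)\ge0$ and $\lambda_r\ge\lambda_\ell$, then
$\alpha_r(\lambda)-\alpha_\ell(\lambda)\ge c\,(\lambda_r-\lambda_\ell)$.
\end{theorem}

\begin{theorem}
\label{thm:level}
If $W(\lambda)=W(\lambda')\ge0$ and $\lambda_r'\ge\lambda_r$, then
$\alpha_r(\lambda')-\alpha_r(\lambda)\ge c\,(\lambda_r'-\lambda_r)$.
\end{theorem}

Since $W$ is strictly increasing in each rate (Lemma~\ref{lem:basic}), Theorem~\ref{thm:level} has the following consequences.

\begin{corollary}
The map $\lambda\mapsto(\alpha_r,\alpha_\ell)$ is injective on $\{W\ge0\}$.
\end{corollary}

\begin{corollary}
The drift $\alpha_r=-\alpha_\ell$ of the process at $\beta=\beta_1(p)$ is a strictly increasing function of $p\in[0,1]$. It vanishes only at $p=\frac12$.
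\end{corollary}

\begin{remark}
By Theorem~\ref{thm:main}, the results of~\cite{Sci94,Swe97} on the extinction time in a long finite interval no longer need an assumption on the size of the asymmetry.
\end{remark}

Let us describe the method and where it comes from. Andjel and Rolla~\cite{AR} prove strict inequalities between critical values of a boundary modified contact process by showing that an edge speed increases strictly. To obtain the increase, they condition on an extreme infection path and move it by one unit. This compares a local change in the dynamics with a translation of the whole configuration, whose effect on the edge is known exactly. Terra~\cite{Ter} follows a similar route for enhanced oriented percolation.

In those works the speed increase comes from raising one parameter. Here one rate goes up and the other goes down, and neither process dominates the other. What we need is a positive lower bound on the Jacobian determinant of $(\alpha_r,\alpha_\ell)$. Its four entries are densities of pivotal arrows, and comparing them up to constants, as in~\cite{AG91}, cannot give its sign. We apply the unit shift of~\cite{AR} to the extreme paths that meet at a pivotal arrow, and we shift only what lies on one side of them. This produces two auxiliary densities. They can be compared with the true ones with no loss in the constants (Proposition~\ref{prop:compare}), and they differ by exactly $1$, because their difference telescopes to a translation (Proposition~\ref{prop:shift}).

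The comparison uses two resampling chains due to van den Berg, H\"aggstr\"om and Kahn~\cite{BHKa,BHKb}, which we run one inside the other. It extends to pivotal configurations the monotonicity of extreme paths found by Gray~\cite{Gra91} and proved by Andjel and Gray~\cite{AG16}.

The notation is fixed in Section~\ref{sec:notation}. Section~\ref{sec:speed} states five propositions and deduces the theorems from them. In Section~\ref{sec:edge} we construct the pivotal densities and prove the telescoping identity. Section~\ref{sec:shift} contains the main comparison, and Section~\ref{sec:local} a local estimate that makes our bounds uniform up to criticality. Section~\ref{sec:block} gives a standard block argument in the form we need, and Section~\ref{sec:open} lists some questions.

\section{Definitions and notation}
\label{sec:notation}

Configurations are subsets of $\Z$, and intervals of sites are intervals of integers. For $\lambda\in[0,\infty)^2$ we write $|\lambda|=\lambda_r+\lambda_\ell$ and $\bar\lambda=(\lambda_\ell,\lambda_r)$. Pairs of rates are ordered coordinatewise.

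In the graphical construction, each site $x$ carries independent Poisson processes of recovery marks, of arrows to $x+1$ and of arrows to $x-1$, with intensities $1$, $\lambda_r$ and $\lambda_\ell$. An \emph{open path} moves forward in time, may follow arrows, and avoids recovery marks. Let $\eta^A_t$ be the set of sites $x$ such that an open path joins $A\times\{0\}$ to $(x,t)$. We write $\eta^-$, $\eta^+$ and $\eta^0$ when $A$ is $(-\infty,0]$, $[0,\infty)$ and $\{0\}$, and we put $R_t=\max\eta^-_t$.

The notation $\hat\eta^B$ is used for a process with rates $\bar\lambda$, started from $B$ and independent of $\eta$. It is the mirror image of a process with rates $\lambda$. It is also the dual process: the set of sites $x$ such that $(x,s)$ is joined to $B\times\{s+u\}$ is independent of $\eta^A_s$ and has the law of $\hat\eta^B_u$.

We shall use six properties of a pair $(C,D)$ of configurations. \emph{Each of them includes the requirement that $0\in C\cap D$.} The first four are
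\begin{align*}
\cZ_r&:\quad C\cap(D+1)=\emptyset,\\
\cY_r&:\quad C\cap(D+1)\cap(-\infty,0]=\emptyset\ \text{ and }\ C\cap D\cap[1,\infty)=\emptyset,\\
\cZ_0&:\quad C\cap D=\{0\},\\
\cM&:\quad C\cap D=\{0\}\ \text{ and }\ {-1}\in C.
\end{align*}
The other two are mirror images: $(C,D)\in\cZ_\ell$ means $(-C,-D)\in\cZ_r$, and $(C,D)\in\cY_\ell$ means $(-C,-D)\in\cY_r$. If $C$ is a forward configuration and $D$ a dual one, then $\cZ_r$, $\cZ_\ell$ and $\cZ_0$ describe a pivotal right arrow, left arrow and recovery mark. The property $\cY_r$ is obtained from $\cZ_r$ by undoing the shift of $D$ on the right of the origin only.

For a property $\cE$, let
\[
n_\cE(C,D)=\#\{(x,y)\in\Z^2:(C-x,D-y)\in\cE\}.
\]
This number does not change if $C$ or $D$ is translated. The \emph{density} of $\cE$ is
\begin{equation}
\label{eq:density}
\E\big[n_\cE(\eta^-_s,\hat\eta^+_u)\big]
=\sum_{a,b\in\Z}\Pb\Big(\big(\eta_s^{(-\infty,a]},\hat\eta_u^{[b,\infty)}\big)\in\cE\Big).
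\end{equation}
The six densities are denoted $Z_r(s,u)$, $Z_\ell(s,u)$, $Z_0(s,u)$, $Y_r(s,u)$, $Y_\ell(s,u)$ and $M(s,u)$. A bar, as in $\bar Z_r$, means that the density is evaluated at $\bar\lambda$ instead of $\lambda$. The pair $(x,y)=(\max C,\min D)$ shows that $Z_r(s,u)\ge1$.

\section{Edge speeds and pivotal densities}
\label{sec:speed}

We begin with some classical facts.

\begin{lemma}
\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(i)] Almost surely, $R_t/t\to\alpha_r=\lim_t\E[R_t]/t=\inf_{t>0}\E[R_t]/t\in[-\infty,\lambda_r]$. By reflection, $\alpha_\ell(\lambda)=\alpha_r(\bar\lambda)$.
\item[(ii)] The functions $\alpha_r$ and $\alpha_\ell$ are non-decreasing and upper semicontinuous, hence continuous along decreasing sequences.
\item[(iii)] For $\eps>0$, $\alpha_r(\lambda_r+\eps,\lambda_\ell)\ge\alpha_r(\lambda)+\eps$ and $\alpha_\ell(\lambda_r,\lambda_\ell+\eps)\ge\alpha_\ell(\lambda)+\eps$.
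\item[(iv)] If the process survives, then $W(\lambda)\ge0$.
\end{enumerate}
\end{lemma}

These go back to~\cite{Dur80}, see also~\cite[\S VI.2]{Lig85}, and symmetry plays no role in them. Part (i) is the subadditive ergodic theorem. Part (ii) holds because $\E[R_t]$ is continuous and non-decreasing in $\lambda$. Part (iii) follows from $Z_r(s,u)\ge1$ and formula~\eqref{eq:russo} below. Part (iv) holds because $\eta^0_t\subseteq\eta^-_t\cap\eta^+_t$.

Let $\Lambda=\{\lambda\in[0,\infty)^2:W(\lambda)>0\}$. The one-sided process survives when its rate is large~\cite{Gri81}, so by (iii) and (iv) we can fix $\beta_0$ such that
\begin{equation}
\label{eq:beta0}
(\beta_0,0)\in\Lambda\quad\text{and}\quad(0,\beta_0)\in\Lambda .
\end{equation}

\begin{proposition}
\label{prop:block}
Let $\lambda\in\Lambda$. Then $(1-\eps)\lambda\in\Lambda$ for some $\eps>0$. Moreover the process survives, and there are $K<\infty$ and $\delta>0$ such that
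$\Pb(\eta^F_t=\emptyset\text{ for some }t)\le Ke^{-\delta|F|}$
for every finite $F\subseteq\Z$.
\end{proposition}

This is a standard type of estimate, cf.~\cite{DG83,Sch86}. A proof is included in \S\ref{sec:block}. It implies that every point of $\Lambda$ has a neighborhood in $[0,\infty)^2$ of the form $\{\lambda\ge\lambda^0\}$ with $\lambda^0\in\Lambda$.

\begin{proposition}
\label{prop:limit}
For each $\lambda^0\in\Lambda$, the six densities are bounded uniformly in $s,u\ge0$ and $\lambda\ge\lambda^0$. For each $\lambda\in\Lambda$ they converge as $s,u\to\infty$, to limits denoted $Z_r,Z_\ell,Z_0,Y_r,Y_\ell,M$. For every Lipschitz curve $\lambda:[0,1]\to\Lambda$,
\begin{equation}
\label{eq:chain}
\alpha_r(\lambda(1))-\alpha_r(\lambda(0))=\int_0^1\big(Z_r\dot\lambda_r+Z_\ell\dot\lambda_\ell\big)\dd\theta .
\end{equation}
Furthermore, on $\Lambda$,
\begin{equation}
\label{eq:euler}
\alpha_r=\lambda_rZ_r+\lambda_\ell Z_\ell-Z_0 .
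\end{equation}
\end{proposition}

In particular, $\alpha_r$, $\alpha_\ell$ and $W$ are locally Lipschitz on $\Lambda$.

\begin{proposition}
\label{prop:shift}
On $\Lambda$, we have $Y_r=Y_\ell+1$.
\end{proposition}

These two propositions are proved in \S\ref{sec:edge}.

\begin{proposition}
\label{prop:compare}
On $\Lambda$, we have
\begin{equation}
\label{eq:key}
Z_r\,\bar Y_\ell\ \ge\ Y_r\,\bar Z_\ell ,
\end{equation}
as well as $Z_\ell\le Y_\ell$ and $Y_r\le Z_r+M$.
\end{proposition}

This is proved in \S\ref{sec:shift}.

\begin{proposition}
\label{prop:local}
There is $c>0$ such that $Z_r\ge c\,Y_r$ everywhere on $\Lambda$.
\end{proposition}

This is proved in \S\ref{sec:local}. Together, the last three propositions bound the Jacobian determinant from below.

\begin{corollary}
\label{cor:jac}
On $\Lambda$, we have $Z_r\bar Z_r-Z_\ell\bar Z_\ell\ge c\,(\bar Z_r+Z_\ell)$.
\end{corollary}

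\begin{proof}
Let $\kappa=Z_r/Y_r\ge c$. By Proposition~\ref{prop:shift} and~\eqref{eq:key}, we have $Z_r=\kappa(Y_\ell+1)$ and $\bar Z_\ell\le\kappa\bar Y_\ell=\kappa(\bar Y_r-1)$. Hence
\[
Z_r\bar Z_r-Z_\ell\bar Z_\ell\ \ge\ \kappa\,(\bar Z_r+Z_\ell)+\kappa\,(\bar Z_rY_\ell-\bar Y_rZ_\ell).
\]
The last term is non-negative, by~\eqref{eq:key} applied at $\bar\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Let $w=W(\lambda)=W(\lambda')$. By Lemma~\ref{lem:basic}(iii), either $\lambda=\lambda'$, or $\lambda_r<\lambda_r'$ and $\lambda_\ell>\lambda'_\ell$. We assume the latter.

Suppose first that $w>0$. The set of points of the rectangle $[\lambda_r,\lambda_r']\times[\lambda_\ell',\lambda_\ell]$ where $W\ge w$ is a compact subset of $\Lambda$ which contains the top side. For $x\in[\lambda_r,\lambda'_r]$, let $f(x)$ be the least $y$ such that $(x,y)$ is in this set. Then $W(x,f(x))=w$. Indeed, this follows from monotonicity if $f(x)=\lambda'_\ell$, and otherwise from the continuity of $W$ on the relatively open set $\Lambda$. The function $f$ is non-increasing, and by Lemma~\ref{lem:basic}(iii) its graph joins $\lambda$ to $\lambda'$. For $x<x'$, the same lemma gives
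\[
f(x)-f(x')\le W(x',f(x))-W(x',f(x'))=W(x',f(x))-W(x,f(x)),
\]
so $f$ is Lipschitz.

We apply~\eqref{eq:chain} to pieces of the graph of $f$ and of its reflection. Since $W$ is constant on the graph,
\[
(Z_r+\bar Z_\ell)+f'(x)\,(Z_\ell+\bar Z_r)=0
\]
for almost every $x$. Therefore, by Corollary~\ref{cor:jac},
\[
\alpha_r(\lambda')-\alpha_r(\lambda)
=\int_{\lambda_r}^{\lambda_r'}(Z_r+f'Z_\ell)\dd x
=\int_{\lambda_r}^{\lambda_r'}\frac{Z_r\bar Z_r-Z_\ell\bar Z_\ell}{\bar Z_r+Z_\ell}\dd x
\ \ge\ c\,(\lambda_r'-\lambda_r).
\]

Now suppose that $w=0$, and let $\eps>0$. The function $y\mapsto W(\lambda_r,y)$ is continuous on $[\lambda_\ell,\infty)$ and grows at least at unit rate, so it takes the value $\eps$ at some $y\in(\lambda_\ell,\lambda_\ell+\eps]$. The same holds for $\lambda'$. We apply the previous case to these two points and let $\eps\downarrow0$, using Lemma~\ref{lem:basic}(ii).
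\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:drift}]
Theorem~\ref{thm:drift} is Theorem~\ref{thm:level} for the pair $\bar\lambda,\lambda$.

For Theorem~\ref{thm:main} we may assume $p>\frac12$, and we regard the speeds as functions of $\beta$. By Lemma~\ref{lem:basic}(iv) and (ii), $W(\beta_1)\ge0$. If $W(\beta_1)$ were positive, Proposition~\ref{prop:block} would give survival below $\beta_1$. So $W(\beta_1)=0$, and Theorem~\ref{thm:drift} yields
\[
\alpha_\ell(\beta_1)\le-\tfrac c2(2p-1)\beta_1<0.
\]
By Lemma~\ref{lem:basic}(ii), $\alpha_\ell(\beta)<0$ for some $\beta>\beta_1$. For this $\beta$ we have $\min\eta^+_t\to+\infty$ a.s. As $\eta^0_t\subseteq\eta^+_t$, there is no local survival, and so $\beta_2\ge\beta>\beta_1$.
\end{proof}

\section{The process and its dual seen from their edges}
\label{sec:edge}

This section contains the proofs of Propositions~\ref{prop:limit} and~\ref{prop:shift}.

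\emph{Notation.} We write $C_s=\eta^-_s-R_s$ and $D_u=\hat\eta^+_u-\min\hat\eta^+_u$. These sets are independent, and $-D_u$ has the law of $C_u$.

The arguments in the next two lemmas are taken from~\cite{GP87} and~\cite[\S4]{AR}.

\begin{lemma}
\label{lem:conv}
For $\lambda\in\Lambda$ and $k\ge0$, the law of $C_s\cap[-k,0]$ converges as $s\to\infty$.
\end{lemma}

\begin{proof}
Take two infinite configurations with maximum $0$ and run them with the same graphical construction. As long as $\eta^0_t\ne\emptyset$, both coincide with $\eta^0_t$ on $[\min\eta^0_t,\infty)$, since paths cannot cross without meeting. If $\eta^0$ dies out, we translate each configuration so that its maximum is $0$ and try again with a fresh graphical construction. After finitely many trials $\eta^0$ survives, and then $|\eta^0_t|\to\infty$ a.s. Hence the probability that the two configurations, seen from their maxima, differ on $[-k,0]$ at time $s$ tends to $0$, uniformly in the initial pair. Taking the pair $(-\infty,0]$ and $C_{s'}$, with $s'$ arbitrary, we see that the laws form a Cauchy family.
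\end{proof}

\begin{lemma}
\label{lem:match}
Let $\lambda^0\in\Lambda$. There are $K'<\infty$ and $\delta'>0$ such that the following holds for all $\lambda\ge\lambda^0$ and $s,u\ge0$. If $x_1,\dots,x_k\le0$ are distinct and $y_1,\dots,y_k\ge0$ are distinct, then
\[
\Pb(\text{there is no $i$ with $x_i\in C_s$ and $y_i\in D_u$})\le K'e^{-\delta'k}.
\]
\end{lemma}

\begin{proof}
Let $K,\delta$ be given by Proposition~\ref{prop:block} at $\lambda^0$. By monotonicity and reflection, they also work for $\eta$ and $\hat\eta$ at every $\lambda\ge\lambda^0$. Let $F\subseteq(-\infty,0]$ be finite, and let $\Gamma$ be the rightmost open path from $(-\infty,0]\times\{0\}$ to time $s$. Given $\Gamma$, the marks and arrows on its left, including the arrows that leave $\Gamma$ towards that side, are still Poisson. Complete them with fresh ones into a new graphical construction. Suppose that a point of $(F+R_s)\times\{s\}$ is reached from time $0$ in the new construction. Following the path backwards until it hits $\Gamma$ or time $0$, we see that this point is infected in $\eta^-$. By duality,
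\[
\Pb(C_s\cap F=\emptyset)\le\Pb(\hat\eta^F_s=\emptyset)\le Ke^{-\delta|F|}.
\]
The same bound holds for $D_u$ and $F\subseteq[0,\infty)$.

Now let $I=\{i:x_i\in C_s\}$. Distinguishing the cases $|I|\le\eps k$ and $|I|>\eps k$, we bound the probability in the statement by
\[
\binom{k}{\lfloor\eps k\rfloor}Ke^{-\delta(1-\eps)k}+Ke^{-\delta\eps k}.
\]
This decays exponentially in $k$ if $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Let $\cE$ be one of the six properties. A pair $(x,y)$ counted by $n_\cE(C_s,D_u)$ has $x\le0\le y$. Let $n^k_\cE\le k+1$ be the number of such pairs with $y-x=k$. It is a function of $C_s\cap[-k-1,0]$ and $D_u\cap[0,k+1]$, so its mean converges by Lemma~\ref{lem:conv}.

If $y-x=k$, the event $(C_s-x,D_u-y)\in\cE$ is contained in an event as in Lemma~\ref{lem:match}, with $k$ pairs of sites. For $\cY_r$ these are $(x+z,y+z-1)$ with $1-y\le z\le0$ and $(x+z,y+z)$ with $1\le z\le-x$. For the other five properties they are read off the definition in the same way. Thus
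\[
\E[n^k_\cE]\le(k+1)K'e^{-\delta'k},
\]
which gives both the uniform bound and the convergence of the densities.

For finite $A$ and $B$, Russo's formula for Poisson processes (see~\cite[Chapter~19]{LP18}) reads
\[
\frac{\partial}{\partial\lambda_r}\Pb(\eta^A_t\cap B\ne\emptyset)
=\int_0^t\sum_x\Pb\big(x\in\eta^A_s,\ x+1\in\hat\eta^B_{t-s},\ \eta^A_s\cap\hat\eta^B_{t-s}=\emptyset\big)\dd s,
\]
and likewise for $\lambda_\ell$ with $x-1$ in place of $x+1$. We integrate along the curve and let $A\uparrow(-\infty,0]$ and $B\uparrow[b,\infty)$. The summands are dominated by $\Pb(x\in\eta^-_s)\,\Pb(x\pm1\in\hat\eta^{[b,\infty)}_{t-s})$, which has Poisson tails in $x$. This gives the increment of $\Pb(R_t\ge b)$ along the curve. Summing over $b$,
\begin{equation}
\label{eq:russo}
\E_{\lambda(1)}[R_t]-\E_{\lambda(0)}[R_t]
=\int_0^1\!\!\int_0^t\big(Z_r(s,t-s)\dot\lambda_r+Z_\ell(s,t-s)\dot\lambda_\ell\big)\dd s\dd\theta .
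\end{equation}
The summation is justified by the uniform bound. (For a non-decreasing curve all terms are non-negative, so~\eqref{eq:russo} then holds outside $\Lambda$ too.) Dividing by $t$ and using bounded convergence, we obtain~\eqref{eq:chain}.

In the same way, the forward equation for $s\mapsto\Pb(\eta^A_s\cap\hat\eta^B_t\ne\emptyset)$ gives
\[
\E[R_{2t}]-\E[R_t]=\int_0^t\big(\lambda_rZ_r+\lambda_\ell Z_\ell-Z_0\big)(s,t)\dd s .
\]
Dividing by $t$ and letting $t\to\infty$, we obtain~\eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
Write $C=C_s$ and $D=D_u$. We show that $n_{\cY_r}(C,D)-n_{\cY_\ell}(C,D)=1$ a.s. Both numbers are a.s.\ finite, by Proposition~\ref{prop:limit}.

We translate $C$ to the right one site at a time, starting from its maximum. Let
\[
C^x=\{z\in C:z<x\}\cup\{z+1:z\in C,\ z\ge x\}.
\]
Let $g(x,b)$ be the indicator of $C^x\cap(D+b)=\emptyset$, and let $g(b)$ be the indicator of $C\cap(D+b)=\emptyset$. Since $C$ is bounded above and $D$ is bounded below,
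\[
\sum_x\big(g(x+1,b)-g(x,b)\big)=g(b)-g(b-1).
\]
The summand vanishes unless $x\in C$, no site of $C$ below $x$ is in $D+b$, and no site of $C$ above $x$ is in $D+b-1$. In that case it equals $+1$ if $(D+b)\cap\{x,x+1\}=\{x+1\}$, it equals $-1$ if $(D+b)\cap\{x,x+1\}=\{x\}$, and it vanishes otherwise. In other words,
\[
g(x+1,b)-g(x,b)=\mathbf 1\{(C-x,D+b-x-1)\in\cY_r\}-\mathbf 1\{(C-x,D+b-x)\in\cY_\ell\}.
\]
We have $g(b)=1$ for $b\ge1$. By Lemma~\ref{lem:match} and the Borel--Cantelli lemma, a.s.\ $g(b)=0$ for all sufficiently negative $b$. Summing over $x$ and $b$ proves the claim. It remains to take expectations and let $s,u\to\infty$.
\end{proof}

\section{Shifting an extreme path}
\label{sec:shift}

We now prove Proposition~\ref{prop:compare}. Inequality~\eqref{eq:key} compares a connection going from a left half-line to a right half-line with a connection going the opposite way. We obtain it by writing the ratio between the probabilities of $\cZ_r$ and $\cY_r$ as the mean of a monotone function of two extreme paths. We work in discrete time, so that all Markov chains are finite, and pass to the limit at the end.

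\emph{Notation.} A \emph{slab} is a directed graph on $\Z\times\{0,\dots,m\}$, with $m\ge1$, of the following kind. For each $k\in\{1,\dots,m\}$ we are given $e_k\in\{-1,1\}$ and $q_k,q_k'\in(0,1)$. From $(x,k-1)$ there is an edge to $(x,k)$, open with probability $q_k$, and an edge to $(x+e_k,k)$, open with probability $q'_k$. Edges are independent. Let $\xi^A$ be the set of $x$ such that an open path joins $A\times\{0\}$ to $(x,m)$.

We fix two independent slabs $H$ and $\hat H$, and put a hat on objects defined in the second one. For non-empty finite intervals $A$ and $B$, we write $P_{A,B}(\cE)=\Pb((\xi^A,\hat\xi^B)\in\cE)$. The relation $A\le A'$ means that $\min A\le\min A'$ and $\max A\le\max A'$. We need one more property,
\[
\cX:\quad 0\in C\cap D\ \text{ and }\ C\cap(D+1)\subseteq\{1\}.
\]
Splitting according to whether $1\in C$, we see that $n_\cX=n_{\cZ_r}+n_\cM$.

\begin{proposition}
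\label{prop:slab}
We have $P_{A,B}(\cZ_r)\le P_{A,B}(\cY_r)\le P_{A,B}(\cX)$. If $A\le A'$ and $B\ge B'$, then
\[
P_{A,B}(\cZ_r)\,P_{A',B'}(\cY_r)\ \ge\ P_{A,B}(\cY_r)\,P_{A',B'}(\cZ_r).
\]
\end{proposition}

Every event in the proof depends on finitely many edges, and we tacitly restrict the slabs to a large finite box. We twice use the fact that a finite Markov chain converges to a unique invariant law if some state can be reached in one step from every state.

The first lemma is a variant of the results of~\cite{BHKa}, and the chain in its proof is theirs. Consider a finite directed graph whose edges are independently open with probabilities in $(0,1)$. Given vertex sets $S$ and $T$, let $E^+_S$ be the set of open edges that lie on an open path starting in $S$, and $E^-_T$ the set of open edges that lie on an open path ending in $T$.

\begin{lemma}
\label{lem:bhk}
Let $S\subseteq S'$ and $T\supseteq T'$, with $S\cap T=S'\cap T'=\emptyset$. There is a coupling of $\omega\sim\Pb(\,\cdot\mid S\not\to T)$ and $\omega'\sim\Pb(\,\cdot\mid S'\not\to T')$ such that
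\[
E^+_S(\omega)\subseteq E^+_{S'}(\omega')\quad\text{and}\quad E^-_T(\omega)\supseteq E^-_{T'}(\omega').
\]
\end{lemma}

\begin{proof}
Consider the chain on $\{S\not\to T\}$ whose step consists of two moves. First, let $V$ be the set of vertices reachable from $S$, and resample from the product measure all edges whose tail is not in $V$. Second, resample all edges from whose head $T$ cannot be reached. The set $V$ is determined by the edges whose tail is in $V$, so the first move preserves the conditional law. The same goes for the second move. If all resampled edges come out closed, the step ends with every edge closed. Hence the chain converges to the conditional law.

Run the chains for $(S,T)$ and $(S',T')$ with the same resampling variables, starting with all edges closed. Suppose both inclusions hold before a first move, so that $V\subseteq V'$. The move does not change $E^+_S$ or $E^+_{S'}$. After it, $E^-_T$ consists of the edges of those paths ending in $T$ which avoid $V$ and are open for the resampling variables. The same description holds for $E^-_{T'}$, with $V'$ in place of $V$. So both inclusions still hold. The second move is symmetric, and a subsequential limit of the joint laws is the required coupling.
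\end{proof}

A \emph{profile} in $H$ is any $\sigma=(\sigma_0,\dots,\sigma_m)\in\Z^{m+1}$. Let $S(\sigma)=\{(x,k):x\le\sigma_k\}$, and let $X(\sigma)$ be the set of $x$ such that $(x,m)$ is reachable from $S(\sigma)$. For a profile $\tau$ in $\hat H$, define $T(\tau)$ and $\hat X(\tau)$ in the same way. Put
\[
G_j(\sigma,\tau)=\Pb\big(X(\sigma)\cap\hat X(\tau)\cap[j,\infty)=\emptyset\big).
\]
This is non-increasing in $\sigma$ and in $\tau$. By translation invariance,
\begin{equation}
\label{eq:transl}
G_{j+1}(\sigma,\tau+1)=G_j(\sigma-1,\tau).
\end{equation}
Reverse the edges of $\hat H$, and identify $(x,m)\in H$ with $(x,\hat m)\in\hat H$ for every $x\ge1$. In this \emph{glued graph}, $G_1(\sigma,\tau)=\Pb(S(\sigma)\not\to T(\tau))$.

The next lemma is our version of the unit shift of~\cite{AR}. A shift of one profile to the right can be read as a shift of the other profile to the left, and each reading gives one of the two monotonicities.

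\begin{lemma}
\label{lem:ratio}
Among profiles with $\sigma_m=\tau_{\hat m}=0$, the ratio
\[
\phi(\sigma,\tau)=\frac{G_1(\sigma,\tau+1)}{G_1(\sigma,\tau)}
\]
is non-increasing in $\sigma$ and non-decreasing in $\tau$.
\end{lemma}

\begin{proof}
We work in the glued graph. Since $T(\tau)\subseteq T(\tau+1)$,
\[
\phi(\sigma,\tau)=\Pb\big(S(\sigma)\not\to T(\tau+1)\,\big|\,S(\sigma)\not\to T(\tau)\big).
\]
By Lemma~\ref{lem:bhk}, under this conditioning the set of vertices reachable from $S(\sigma)$ increases stochastically with $\sigma$. This gives the first assertion.

For the second, let $o$ be the vertex $(0,m)$ of $H$. By~\eqref{eq:transl}, $G_1(\sigma,\tau+1)=G_0(\sigma-1,\tau)$. Since $0\in\hat X(\tau)$, this is the probability that $S(\sigma-1)$ is joined neither to $T(\tau)$ nor to $o$. Also $S(\sigma-1)\subseteq S(\sigma)$. Dividing both terms of the ratio by $G_1(\sigma-1,\tau)$, we get
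\[
\phi(\sigma,\tau)=
\frac{\Pb\big(S(\sigma-1)\not\to o\,\big|\,S(\sigma-1)\not\to T(\tau)\big)}
{\Pb\big(S(\sigma)\not\to T(\tau)\,\big|\,S(\sigma-1)\not\to T(\tau)\big)} .
\]
Let $\tau$ increase, and apply Lemma~\ref{lem:bhk} again. The set reachable from $S(\sigma-1)$ decreases stochastically, so the numerator cannot decrease. The set of vertices from which $T(\tau)$ can be reached increases stochastically, so the denominator cannot increase.
\end{proof}

We turn to extreme paths. A \emph{path} in $H$ will now mean a sequence $\gamma=(\gamma_0,\dots,\gamma_m)$ that follows the edges. The two possible steps in a layer differ by one, so $\gamma_{k-1}<\gamma'_{k-1}$ implies $\gamma_k\le\gamma'_k$. Consequently $\gamma\wedge\gamma'$ and $\gamma\vee\gamma'$ are paths made of edges of $\gamma$ and $\gamma'$, and every edge not on $\gamma$ is either on its left or on its right. If $0\in\xi^A$, there are thus a leftmost and a rightmost open path from $A$ to $0$.

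For a path $\gamma$ from $A$ to $0$, let $\sigma(\gamma)$ be the profile $(\max A,\gamma_1,\dots,\gamma_m)$. For a path $\hat\gamma$ from $B$ to $0$ in $\hat H$, define $\tau(\hat\gamma)$ in the same way.

\begin{lemma}
\label{lem:explore}
The event that $\gamma$ is the leftmost open path from $A$ to $0$ is determined by the edges on $\gamma$ or on its left. On this event, those edges also determine $\xi^A\cap(-\infty,0]$, while
\[
\xi^A\cap[0,\infty)=X(\sigma(\gamma))\cap[0,\infty).
\]
The last set depends only on the edges on the right of $\gamma$.
\end{lemma}

\begin{proof}
If $\gamma$ is open and $\gamma'$ is an open path from $A$ to some $x\le0$, then so is $\gamma\wedge\gamma'$. This gives the first two assertions.

We have $\xi^A\subseteq X(\sigma(\gamma))$, and both sets contain $0$. Take an open path from $S(\sigma(\gamma))$ to $(x,m)$ with $x\ge1$, and let $(z,k)$ be its last vertex in $S(\sigma(\gamma))$. The next vertex is strictly on the right of $\gamma$, so $z\ge\gamma_k$. Hence $(z,k)$ is on $\gamma$ or in $A\times\{0\}$, and the rest of the path uses only edges on the right of $\gamma$. This gives the other two assertions.
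\end{proof}

Suppose $P_{A,B}(\cY_r)>0$. Let $\mu_{A,B}$ be the law of the edges of both slabs given that $(\xi^A,\hat\xi^B)\in\cY_r$. Denote by $\Gamma$ and $\hat\Gamma$ the leftmost open paths from $A$ and from $B$ to $0$.

\begin{lemma}
\label{lem:order}
If $A\le A'$ and $B\ge B'$, then $\mu_{A,B}$ and $\mu_{A',B'}$ can be coupled so that $\Gamma\le\Gamma'$ and $\hat\Gamma\ge\hat\Gamma'$.
\end{lemma}

\begin{proof}
We alternate between the two sides, as in~\cite[\S3.1]{BHKb}, but each side is now resampled from a conditional law.

In a \emph{right move}, we draw a sample $\omega$ on the glued graph conditioned on $S(\sigma(\Gamma))\not\to T(\tau(\hat\Gamma))$. We copy from $\omega$ the states of the edges on the right of $\Gamma$ and $\hat\Gamma$. By Lemma~\ref{lem:explore}, this resamples those edges from their conditional law under $\mu_{A,B}$, given the leftmost paths and the other edges. So $\mu_{A,B}$ is preserved.

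A \emph{left move} is the mirror image of this, with one difference. The condition that $\cY_r$ imposes on the left is $\xi^A\cap(\hat\xi^B+1)\cap(-\infty,0]=\emptyset$, so we now glue $(x,m)$ to $(x-1,\hat m)$ for $x\le0$. The sets playing the roles of $S$ and $T$ consist of the vertices on or to the right of the rightmost open paths, together with $A\times\{0\}$ and $B\times\{0\}$ respectively. They are disjoint. By the mirror image of Lemma~\ref{lem:explore}, this move also preserves $\mu_{A,B}$.

One step of the chain is a right move followed by a left move. Call \emph{maximal} the largest of all paths, open or not, from $A$ to $0$ and from $B$ to $0$. With positive probability, the right move opens exactly those resampled edges that lie on the maximal paths, and the left move closes every edge that it resamples. The step then ends in the state where only the maximal paths are open. Hence the chain converges to $\mu_{A,B}$.

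Start the chains for $(A,B)$ and $(A',B')$ from these special states, in which the paths are ordered as in the statement. Suppose that $\Gamma\le\Gamma'$ and $\hat\Gamma\ge\hat\Gamma'$ before a right move. The sets used in the two moves satisfy $S\subseteq S'$ and $T\supseteq T'$, so we can couple $\omega$ and $\omega'$ by Lemma~\ref{lem:bhk}. Let $\rho$ and $\rho'$ be the rightmost open paths from $A$ and $A'$ to $0$ after the move.

Each edge of $\rho$ on the right of $\Gamma$ belongs to $E^+_S(\omega)$, as one sees by following $\rho$ backwards until it meets $\Gamma$ or $A\times\{0\}$. Such an edge is therefore open in $\omega'$. Now $\rho\vee\Gamma'$ is a path from $A'$ to $0$. Each of its edges either lies on $\Gamma'$, or is an edge of $\rho$ on the right of $\Gamma'$, and hence of $\Gamma$. So this path is open in the second chain after the move, which shows that $\rho\le\rho'$. The inclusion $E^-_T(\omega)\supseteq E^-_{T'}(\omega')$ gives $\hat\rho\ge\hat\rho'$ in the same way.

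Since Lemma~\ref{lem:bhk} holds on any directed graph, the mirror image of this argument applies to the left move. It turns the order of the rightmost paths back into the order of the leftmost paths. The order thus holds after every step, and it passes to the limit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slab}]
Each of $\cZ_r$, $\cY_r$ and $\cX$ is the intersection of
\[
\cL=\{0\in\xi^A\cap\hat\xi^B,\ \xi^A\cap(\hat\xi^B+1)\cap(-\infty,0]=\emptyset\}
\]
with a condition on the right. Condition on $\Gamma$, $\hat\Gamma$ and the edges on their left, and write $\sigma=\sigma(\Gamma)$ and $\tau=\tau(\hat\Gamma)$. By Lemma~\ref{lem:explore}, this determines whether $\cL$ occurs and leaves the edges on the right unconditioned. Moreover, $\hat X(\tau)+1$ has the law of $\hat X(\tau+1)$. So, on $\cL$, the conditional probabilities of $\cZ_r$, $\cY_r$ and $\cX$ are respectively
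\[
G_1(\sigma,\tau+1),\qquad G_1(\sigma,\tau),\qquad G_2(\sigma,\tau+1)=G_1(\sigma-1,\tau).
\]
These are in non-decreasing order, which proves the first assertion.

For the second we may now assume that $P_{A,B}(\cY_r)$ and $P_{A',B'}(\cY_r)$ are positive, since otherwise both sides vanish. The above computation gives
\[
\frac{P_{A,B}(\cZ_r)}{P_{A,B}(\cY_r)}=\int\phi\big(\sigma(\Gamma),\tau(\hat\Gamma)\big)\dd\mu_{A,B}.
\]
In the coupling of Lemma~\ref{lem:order}, the profiles satisfy $\sigma\le\sigma'$ and $\tau\ge\tau'$. By Lemma~\ref{lem:ratio}, the ratio for $(A,B)$ is at least the ratio for $(A',B')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Fix $s,u>0$. For large $n$, let $h=s/n$, and let $H$ have $m=2n$ layers with $q_k=1-h/2$. Take $(e_k,q'_k)=(1,\lambda_rh+h^2)$ for odd $k$ and $(e_k,q'_k)=(-1,\lambda_\ell h+h^2)$ for even $k$. Over two layers, the probability of going from a finite set to a different one is $h$ times the rate of the contact process, up to $O(h^2)$. As the contact process does not explode, the law of $\xi^A$ converges in total variation to that of $\eta^A_s$. Approximating $\hat\eta^B_u$ in the same way, we see that Proposition~\ref{prop:slab} holds for $(\eta^A_s,\hat\eta^B_u)$.

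Given $a,b,a',b'\in\Z$ and a large $N$, we apply it to
\[
A=[-N,a]\ \le\ A'=[a',N]\qquad\text{and}\qquad B=[b,N]\ \ge\ B'=[-N,b'].
\]
As $N\to\infty$, the configurations increase to those started from half-lines, and the indicators of our properties converge. We then sum over $a,b,a',b'$. By~\eqref{eq:density}, the probabilities of $\cZ_r$, $\cY_r$ and $\cX$ for $(A,B)$ sum to $Z_r(s,u)$, $Y_r(s,u)$ and $(Z_r+M)(s,u)$. By reflection, those of $\cZ_r$ and $\cY_r$ for $(A',B')$ sum to $\bar Z_\ell(s,u)$ and $\bar Y_\ell(s,u)$. Letting $s,u\to\infty$ gives~\eqref{eq:key}, $Y_r\le Z_r+M$ and $\bar Z_\ell\le\bar Y_\ell$. The last inequality, applied at $\bar\lambda$, is $Z_\ell\le Y_\ell$.
\end{proof}

\section{Adding a recovery mark}
\label{sec:local}

Here we prove Proposition~\ref{prop:local}. In view of Proposition~\ref{prop:compare}, we have to bound $M$ by a multiple of $Z_r$. A configuration counted by $M$ becomes one counted by $Z_r$ if the pivotal site recovers just before time $s$. The point is to check that there is usually room for this recovery mark.

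\begin{lemma}
\label{lem:mark}
Let $\lambda\in\Lambda$ and $\Theta=2|\lambda|Z_0+\lambda_rZ_r+\lambda_\ell Z_\ell$. Then $Z_r\ge hM-\frac12h^2\Theta$ for every $h>0$.
\end{lemma}

\begin{proof}
Fix $s>h$ and $u>0$, and use a single graphical construction on $[0,s+u]$. Let $\zeta^b_v$ be the set of sites joined to $[b,\infty)\times\{s+u\}$ by an open path that starts just after time $v$. Consider the events
\[
\cM_{x,b}=\{\eta^-_s\cap\zeta^b_s=\{x\},\ x-1\in\eta^-_s\},\qquad
\cZ_{x,b}=\{\eta^-_s\cap\zeta^b_s=\emptyset,\ x-1\in\eta^-_s,\ x\in\zeta^b_s\}.
\]
Summed over $x$ and $b$, their probabilities give $M(s,u)$ and $Z_r(s,u)$. Let $s-U_x$ be the time of the last arrow before $s$ that starts or ends at $x$, with $U_x=s$ if there is none.

Condition on everything except the recovery marks on $\{x\}\times(s-U_x,s]$. The only effect of these marks on $\eta^-_s$ and $\zeta^b_s$ is to remove $x$ from $\eta^-_s$. The event $\cM_{x,b}$ requires the segment to have no marks, which has probability $e^{-U_x}$. If it occurs when there are none, then $\cZ_{x,b}$ occurs when there are some. Hence
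\begin{equation}
\label{eq:room}
\Pb(\cZ_{x,b})\ge\E[e^{U_x}-1;\cM_{x,b}]\ge\int_0^h\Pb(\cM_{x,b},\,U_x>t)\dd t .
\end{equation}

Suppose that $\cM_{x,b}$ occurs and $U_x<s$, and put $v=s-U_x$. No arrow enters $x$ during $(v,s]$, so every open path from $(-\infty,0]\times\{0\}$ to $[b,\infty)\times\{s+u\}$ stays at $x$ during this interval. Thus $\eta^-_v\cap\zeta^b_v=\{x\}$, where $\eta^-_v$ includes the effect of the arrow at time $v$. If we delete this arrow, then either the intersection is still $\{x\}$, or it is empty and the arrow went from a site of $\eta^-_v$ to the site $x\in\zeta^b_v$. The four kinds of arrows at $x$ have total rate $2|\lambda|$. By the Mecke equation~\cite[Theorem~4.1]{LP18}, for $t\le h$,
\[
\sum_{x,b}\Pb(\cM_{x,b},\,U_x\le t)\le\int_0^t\big(2|\lambda|Z_0+\lambda_rZ_r+\lambda_\ell Z_\ell\big)(s-t',u+t')\dd t'.
\]
The right-hand side is bounded and tends to $t\Theta$ as $s,u\to\infty$. Summing~\eqref{eq:room} over $x$ and $b$ and taking this limit proves the lemma.
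\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $Q=Z_r+M$. By Propositions~\ref{prop:shift} and~\ref{prop:compare},
\[
Z_\ell+1\le Y_\ell+1=Y_r\le Q.
\]
On $\Lambda$ we have $-\alpha_r<\alpha_\ell\le\lambda_\ell$, so~\eqref{eq:euler} gives $Z_0\le\lambda_rZ_r+\lambda_\ell(Z_\ell+1)\le|\lambda|Q$. Therefore $\Theta\le(2|\lambda|^2+|\lambda|)Q$. Taking $h=(2|\lambda|^2+|\lambda|)^{-1}$ in Lemma~\ref{lem:mark}, we get $Z_r\ge h(Q-Z_r)-hQ/2$, and so
\[
Y_r\le Q\le(4|\lambda|^2+2|\lambda|+2)\,Z_r .
\]
This settles the case $|\lambda|\le2\beta_0$. If $|\lambda|>2\beta_0$, then $\lambda$ dominates one of the two points in~\eqref{eq:beta0}. In that case $Y_r$ is bounded by a universal constant, by Proposition~\ref{prop:limit}, while $Z_r\ge1$.
\end{proof}

\section{Survival when the edges separate}
\label{sec:block}

It remains to prove Proposition~\ref{prop:block}. We carry out the block construction of~\cite{DG83,Dur84} in a moving frame. As in~\cite[\S5]{AR}, finitely many edge processes suffice to confine a path. We use the following estimate from~\cite[\S10]{Dur84}: in supercritical oriented bond percolation in the plane, the probability that no infinite open path starts from a given set of $k$ sites of level $0$ is at most $K_0e^{-\delta_0k}$, with $K_0<\infty$ and $\delta_0>0$ not depending on the set.

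\begin{proof}[Proof of Proposition~\ref{prop:block}]
By reflection we may assume $\lambda_r>0$. Let $\alpha=W/2$ and $v=(\alpha_r-\alpha_\ell)/2$. For a large $L$, we use the coordinates $\big(\frac{x-vt}{\alpha L},\frac tL\big)$. By Lemma~\ref{lem:basic}(i), as $L\to\infty$, right and left edges started from half-lines converge in probability to straight lines of velocities $+1$ and $-1$, uniformly on bounded time intervals.

We claim that, with probability tending to $1$, there is an open path $\gamma$ with $|\gamma(t)-t|\le\frac1{10}$ for all $t\in[0,2]$. Put $\eps=\frac1{60}$ and $t_j=j\eps$. Consider the right edge started from $(-\infty,0]$ at time $0$. For $0\le j<120$, consider also the right and left edges started at time $t_j$ from the two half-lines with endpoint $t_j-3\eps$. With probability tending to $1$, all these edges stay within $\eps$ of their limits up to time $2$. On this event, let $\gamma$ be an open path from $(-\infty,0]\times\{0\}$ to the position of the first edge at time $2$. Then $\gamma(t)\le t+\eps$ and $\gamma(2)\ge2-\eps$. We must have $\gamma(t_j)>t_j-3\eps$, because otherwise $\gamma(2)\le2-2\eps$. Comparing $\gamma$ with the left edge started at time $t_j$ now gives $\gamma(t)\ge t-6\eps$ on $[t_j,t_{j+1}]$. This proves the claim. It holds equally for velocity $-1$, and uniformly over translations.

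For $n\ge0$ and $i+n$ even, call $(i,n)$ \emph{good} if there are open paths $\gamma^+_{i,n}$ and $\gamma^-_{i,n}$ with
\[
\big|\gamma^\pm_{i,n}(t)-\tfrac i2\mp(t-n-\tfrac12)\big|\le\tfrac1{10}\qquad\text{for }t\in[n,n+2].
\]
These two paths meet during $[n+0.4,n+0.6]$. If $(i\pm1,n+1)$ is also good, then $\gamma^\pm_{i,n}$ meets $\gamma^\mp_{i\pm1,n+1}$ during $[n+1.15,n+1.35]$. So the infection lasts forever if the interval $J_i=[\frac i2-0.6,\frac i2-0.4]$ is infected at time $0$ and an infinite oriented path of good sites starts from $(i,0)$.

Declare an oriented bond open if both its endpoints are good. The bonds have a finite range of dependence which does not grow with $L$. By~\cite{LSS97}, there is $\eps_0>0$ such that they dominate supercritical independent percolation whenever each site is good with probability at least $1-\eps_0$. Fix $L$ so that this probability is at least $1-\eps_0/2$. Goodness depends on a region of bounded size, so the domination persists at rates $(1-2\eps_1)\lambda$ for some $\eps_1>0$, if we keep the same coordinates. We work with these smaller rates.

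Given a finite $F$, choose at least $|F|/(2\alpha L+2)$ of its sites $x$ so that the intervals $[x,x+\lceil2\alpha L\rceil]$, in the original coordinates, are disjoint. Each chosen site infects its whole interval at time $1$, using only marks and arrows inside it, independently and with a fixed positive probability. We start the block construction at time $1$. Each of the intervals contains some $J_i$ with $i$ even. So the extinction probability is at most $K_0\E[e^{-\delta_0N}]$, where $N$ is the binomial number of successes. This is at most $Ke^{-\delta|F|}$ for suitable $K$ and $\delta>0$.

By monotonicity, the same bound holds at $\lambda$. Taking $F$ large and using $\eta^F_t=\bigcup_{x\in F}\eta^{\{x\}}_t$, we see that the process survives at $(1-2\eps_1)\lambda$. By Lemma~\ref{lem:basic}(iii) and (iv), $(1-\eps_1)\lambda\in\Lambda$.
\end{proof}

\section{Open problems}
\label{sec:open}

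\begin{enumerate}
\item Does Theorem~\ref{thm:drift} hold with $c=1$?
\item At what rate does $\beta_2(p)-\beta_1(p)$ vanish as $p\to\frac12$?
\item Is there an intermediate phase for every asymmetric nearest-neighbor contact process on $\Z^d$ with $d\ge2$? The proof in Section~\ref{sec:shift} depends on the existence of extreme paths.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AG91} M.~Aizenman and G.~Grimmett (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Statist. Phys.} \textbf{63}, 817--835.

\bibitem{AG16} E.~D.~Andjel and L.~F.~Gray (2016). Extreme paths in oriented two-dimensional percolation. \emph{J. Appl. Probab.} \textbf{53}, 369--380.

\bibitem{AR} E.~Andjel and L.~T.~Rolla (2023). On the one-dimensional contact process with enhancements. arXiv:2312.02059.

\bibitem{BHKa} J.~van den Berg, O.~H\"aggstr\"om and J.~Kahn (2006). Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} \textbf{29}, 417--435.

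\bibitem{BHKb} J.~van den Berg, O.~H\"aggstr\"om and J.~Kahn (2006). Proof of a conjecture of N.~Konno for the 1D contact process. In \emph{Dynamics \& Stochastics}, IMS Lecture Notes Monogr. Ser. \textbf{48}, 16--23.

\bibitem{Dur80} R.~Durrett (1980). On the growth of one dimensional contact processes. \emph{Ann. Probab.} \textbf{8}, 890--907.

\bibitem{Dur84} R.~Durrett (1984). Oriented percolation in two dimensions. \emph{Ann. Probab.} \textbf{12}, 999--1040.

\bibitem{DG83} R.~Durrett and D.~Griffeath (1983). Supercritical contact processes on $\Z$. \emph{Ann. Probab.} \textbf{11}, 1--15.

\bibitem{GP87} A.~Galves and E.~Presutti (1987). Edge fluctuations for the one-dimensional supercritical contact process. \emph{Ann. Probab.} \textbf{15}, 1131--1145.

\bibitem{Gra91} L.~Gray (1991). Is the contact process dead? In \emph{Mathematics of Random Media}, Lectures in Appl. Math. \textbf{27}, Amer. Math. Soc., 19--29.

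\bibitem{Gri81} D.~Griffeath (1981). The basic contact processes. \emph{Stochastic Process. Appl.} \textbf{11}, 151--185.

\bibitem{LP18} G.~Last and M.~Penrose (2018). \emph{Lectures on the Poisson Process}. Cambridge University Press.

\bibitem{Lig85} T.~M.~Liggett (1985). \emph{Interacting Particle Systems}. Springer, New York.

\bibitem{LSS97} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey (1997). Domination by product measures. \emph{Ann. Probab.} \textbf{25}, 71--95.

\bibitem{Sci94} R.~Schinazi (1994). The asymmetric contact process on a finite set. \emph{J. Statist. Phys.} \textbf{74}, 1005--1016.

\bibitem{Sch86} R.~H.~Schonmann (1986). The asymmetric contact process. \emph{J. Statist. Phys.} \textbf{44}, 505--534.

\bibitem{Swe97} T.~Sweet (1997). The asymmetric contact process at its second critical value. \emph{J. Statist. Phys.} \textbf{86}, 749--764.

\bibitem{Ter} C.~Terra (2025). Monotonicity of the critical point in two-dimensional oriented percolation with enhancement. arXiv:2502.10315.

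\end{thebibliography}

\end{document}
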